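\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}
\title{Simple $PD_4$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed aspherical smooth 4-manifolds whose fundamental groups are simple.
They are unions of surface bundles over 2-orbifolds,
glued by maps which do not respect the fibres.
Torus bundles over them give closed aspherical manifolds
with no non-trivial finite covers in every dimension $n\geq4$.
\end{abstract}

\maketitle

\section{Introduction}

The basic examples of Poincar\'e duality groups of dimension $n$ ($PD_n$-groups)
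are the fundamental groups of closed aspherical $n$-manifolds.
For $n\leq3$ these fundamental groups are residually finite,
by \cite{He} and geometrization.
In higher dimensions they need not be, as Raghunathan \cite{Ra} and Mess \cite{Me} showed,
and the reflection group trick of Davis gives many other exotic examples
(see \cite[\S2]{Lu}).
These examples still have plenty of quotients.

We consider the question of whether a $PD_n$-group can be simple.
As far as we know, no example has been found before, in any dimension.
Camm \cite{Ca} constructed simple amalgams of free groups,
but they are not finitely presentable.
The first simple groups with a finite classifying space were those of Burger and Mozes \cite{BM}.
These are lattices in products of trees, and are not $PD_n$-groups.

Our starting point is the work of Hillman and Kochloukova on pro-$p$ completions \cite{HK}.
In \cite[Theorem 8.1]{HK} they glue two aspherical 4-manifolds along a 3-torus,
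by a map which exchanges two directions,
so that the homology class which survives on one side dies on the other.
The resulting group is perfect, and hence has trivial pro-$p$ completions.
They then take a circle bundle to pass to dimension 5.
We use the same exchange of two directions, but with pieces which are surface bundles,
so that it exchanges two fibrations of the common boundary.
This can be made to destroy all proper quotients, not only the abelian ones.

\medskip
{\bf Theorem A.} {\it
There are infinitely many pairwise non-isomorphic simple groups
which are fundamental groups of closed, orientable, aspherical smooth $4$-manifolds.}

\medskip
No closed aspherical manifold of dimension 1, 2 or 3 has this property.
The second step of Hillman and Kochloukova then gives the following.

\medskip
{\bf Theorem B.} {\it
For every $n\geq4$ there is a closed, orientable, aspherical smooth $n$-manifold
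whose fundamental group $\pi$ is a perfect central extension
of an infinite simple group by $\Z^{n-4}$.
Every proper normal subgroup of $\pi$ is central.
In particular, the profinite completion of $\pi$ is trivial,
and so is every finite dimensional linear representation of $\pi$.}

\medskip
The proof of Theorem A has three steps.
Let $N$ be a non-trivial normal subgroup.
We first show that $N$ contains an essential loop in a fibre.
We then pass back and forth between two fibrations of one 3-manifold.
Each passage divides the number of crossings with a certain pair of curves by at least 3,
and so $N$ contains an essential loop in one half of the fibre.
Finally we show that such a relation forces this half to collapse.
For this we generate the mapping class groups of a whole tower of covers from two of them.
The idea for this last step comes from the work of Barnea, Ershov, Le Boudec, Reid,
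Vannacci and Weigel on simple subgroups of the commensurator of a free group \cite{BELRVW},
together with Scott's method of lifting a closed geodesic to a simple one \cite{Sc}.

Section \ref{prelim} collects the results that we quote,
and Section \ref{aux} has two lemmas on surfaces.
Sections \ref{trees} and \ref{covers} treat the first and third steps in general form.
The manifolds are constructed in Section \ref{construction},
and Theorems A and B are proved in Sections \ref{simple} and \ref{higher}.

\section{Preliminaries}
\label{prelim}

Surfaces are compact, connected and oriented,
and their diffeomorphisms preserve the orientation.
A {\it curve} is a simple closed curve, and $T_c$ is the Dehn twist about $c$.
If $X$ is a surface then $\Mod(X)$ is its mapping class group relative to $\partial X$,
and $X^+$ is the closed surface obtained by capping off $\partial X$ with discs.
If $X$ has positive genus then $\Mod(X)$ acts transitively on the non-separating curves,
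and these curves normally generate $\pi_1X$.

\begin{theorem}\cite[Chapters 4--6]{FM}
\label{mcg}
Let $X$ be a surface of genus $g\geq2$.

a) $\Mod(X)$ is generated by finitely many twists about non-separating curves.
Any two such curves are joined by a sequence of curves in which consecutive terms meet once.

b) If $g\geq3$ then $\Mod(X)$ is perfect.

c) If $\partial X$ is connected then $\Mod(X)$ maps onto $\mathrm{Sp}(H_1(X;\Z))$.
\end{theorem}

We also need the generators of Gervais, in the following form.
(Part (b) follows from his star relations.)

\begin{theorem}\cite{Ge}
\label{gervais}
a) Let $X$ have genus $g\geq1$,
and let $(c_i,d_i)$, for $1\leq i<g$, be mutually disjoint pairs of curves,
with $c_i$ meeting $d_i$ once.
Let $X_0$ be the holed torus obtained by cutting along the $c_i$.
Then $\Mod(X)$ is generated by the image of $\Mod(X_0)$ and the twists $T_{d_i}$.

b) Let a holed torus $X_0$ be cut by disjoint curves into a cycle of pairs of pants,
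and let $u$ be a curve meeting each of these curves once.
Then $\Mod(X_0)$ is generated by the twists about these curves, $u$ and the boundary curves.
\end{theorem}

A {\it surface group} is the fundamental group of a closed surface of genus $\geq2$.
In such a group the centralizers of non-trivial elements are cyclic.
Surface groups are residually free \cite{Ba}, and hence residually finite 2-groups.
A non-trivial commutator in a free group is not a proper power \cite{Sch}.
Every group $H$ has a largest locally nilpotent normal subgroup $HP(H)$,
its Hirsch-Plotkin radical \cite[\S12.1]{Rob}.
This is characteristic, and so $HP(K)=K\cap HP(H)$ whenever $K$ is normal in $H$.

Let $O$ be the disc with two cone points, of orders 2 and 3.
Its orbifold fundamental group is
\[
\Gamma=\langle\alpha,\beta\mid\alpha^2=\beta^3=1\rangle,
\]
and $\partial O$ represents $\phi=\alpha\beta$.
Note that $\phi$ normally generates $\Gamma$.
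The universal cover $\widetilde{O}$ is contractible,
and its boundary lines correspond to the cosets in $\Gamma/\langle\phi\rangle$.
Let $\deg:\Gamma\to\Z/6\Z$ be the abelianization, with $\deg\phi=1$.
The corresponding cover of $O$ is a one-holed torus,
and so $\Gamma'$ is free, with a basis $\{a,b\}$ such that $\phi^6=(ba)^{-1}ab$.

Suppose that a subgroup $\Delta$ of finite index in $\Gamma$ acts
on a closed surface $\Sigma$ of genus $\geq2$, and that its finite subgroups act freely.
Then $(\widetilde{O}\times\Sigma)/\Delta$ is a compact orientable aspherical 4-manifold.
We call it a {\it bundle}, and we call the action its {\it monodromy}.
Its fundamental group is an extension of $\Delta$ by $\pi_1\Sigma$.
Its boundary components are mapping tori, and they are $\pi_1$-injective.

A connected trivalent graph in the plane determines a transitive action of $\Gamma$
on its oriented edges, in which $\alpha$ reverses an edge
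and $\beta$ rotates it about its initial vertex.
The corresponding cover of $O$ is a regular neighbourhood of the graph.
We apply this to a tree with $k\geq3$ leaves and trivalent interior vertices,
with a small loop attached at each leaf.
There are $6k-6$ oriented edges, and we obtain a free subgroup of finite index
\[
\Delta_k=\langle g_0,g_1,\dots,g_k\mid g_0g_1\cdots g_k=1\rangle<\Gamma,
\]
whose boundary elements are $g_i=d_i\phi^{m_i}d_i^{-1}$,
where $d_i\in\Gamma$, $m_0=5k-6$ and $m_i=1$ for $i\geq1$.
We may assume that $d_1=1$.

\section{Some auxiliary results}
\label{aux}

\begin{lemma}
\label{cycle}
Let $X$ be cut by disjoint curves $v_1,\dots,v_6$ into a cycle of surfaces
$K_1,\dots,K_6$ of positive genus, and let $u$ be a curve meeting each $v_i$ once.
Then $\Mod(X)$ is generated by $T_u$ and the images of the groups $\Mod(K_i)$.
\end{lemma}

\begin{proof}
The arc $u\cap K_i$ joins distinct boundary components of $K_i$,
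so its complement has the same genus as $K_i$.
The genus of $X$ is one more than the sum of these genera.
Hence we may choose each of the pairs in Theorem \ref{gervais}(a)
to lie in some $K_i\setminus u$.
After cutting, each $K_i$ becomes an annulus with holes.
We divide it into pairs of pants, with one hole each, by curves which meet $u$ once.
Every generator given by Theorem \ref{gervais}, other than $T_u$,
is then supported in some $K_i$.
\end{proof}

The next lemma provides the part of the monodromy
that will be used in the first step of the proof.
Diffeomorphisms act on cohomology on the left, by $g\mu=(g^{-1})^*\mu$.

\begin{lemma}
\label{Z}
Let $Z$ be a surface of genus $8$ with one boundary component,
and let $p_1,q_1,\dots,p_8,q_8$ be standard generators of $\pi_1Z$, based on $\partial Z$.
Let $Z'$ be the complement of a regular neighbourhood of $\partial Z\cup p_1\cup q_1$,
and let $\mu\in H^1(Z;\Z)$ have value $1$ on $p_1$ and $0$ on the other generators.
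Then $\Gamma'$ acts on $Z$ by diffeomorphisms which are the identity near $\partial Z$,
in such a way that
\begin{enumerate}
\item $\phi^6$ is isotopic rel $\partial Z$ to a diffeomorphism $\psi$ supported in $Z'$;
\item $a(p_1)=p_2$ in $\pi_1Z$;
\item $(\phi^{6j}-1)^ng\mu\neq0$ for all $g\in\Gamma'\setminus\langle\phi^6\rangle$,
$j\neq0$ and $n\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $\Gamma'$ in $\mathrm{SL}(2,\Z)$ by
$a\mapsto\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$b\mapsto\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$.
The image $A$ of $\phi^6$ has trace 18.
Let $Q=H_1(\Gamma';\F_2)$, written multiplicatively, and let $\Gamma'$ act on
\[
\Lambda=M_2(\Z)\oplus\Z[Q]
\]
by conjugation on the first summand and by translation on the second.
Put $u_1=(A,1)$.
This is fixed by $\phi^6$,
so we may set $u_2=au_1$, $u_3=bu_1$ and $u_4=abu_1=bau_1$.
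These four elements, together with a basis $u_5,\dots,u_8$ of $M_2(\Z)$,
form a basis of $\Lambda$.
The first four members $u_1^*,\dots,u_4^*$ of the dual basis
are the coordinate functions of $\Z[Q]$.
Identify $H_1(Z;\Z)$ with the symplectic lattice $\Lambda^*\oplus\Lambda$
by $[p_i]=u_i^*$ and $[q_i]=u_i$.
Then $a$ takes the pairs $([p_i],[q_i])$ numbered 1 and 3 to those numbered 2 and 4,
while $b$ takes the pairs numbered 1 and 2 to those numbered 3 and 4.

For $i<j$ there is an $s_{ij}\in\Mod(Z)$ which takes $(p_1,q_1,p_2,q_2)$ to $(p_i,q_i,p_j,q_j)$,
obtained by moving handles past one another.
The symplectic maps $s_{24}^{-1}as_{13}$ and $s_{34}^{-1}b$ fix the first two pairs.
By Theorem \ref{mcg}(c) they are induced by mapping classes $a'$ and $b'$
supported in the last six handles.
We let $a$ and $b$ act on $Z$ by diffeomorphisms representing
$s_{24}a's_{13}^{-1}$ and $s_{34}b'$.
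Then (2) holds, and both $ab$ and $ba$ take $(p_1,q_1)$ to $(p_4,q_4)$ in $\pi_1Z$.
So $\phi^6$ fixes $p_1$ and $q_1$.
This gives (1), since homotopic systems of arcs are isotopic.

The class $\mu$ is Poincar\'e dual to $\pm u_1$.
Conjugation by $A^j$ is diagonalizable over $\R$.
So if $(\phi^{6j}-1)^ngu_1=0$ then, on projecting to $M_2(\Z)$,
we see that $gAg^{-1}$ commutes with $A^j$.
Since $\phi^6$ is not a proper power in the free group $\Gamma'$,
this implies that $g\in\langle\phi^6\rangle$.
\end{proof}

We now induce this action up to $\Gamma$.
Let $r$ be a rotation of order 6 of a disc, and delete a free orbit of six small discs.
Let $g\in\Gamma$ act on what remains as $r^{\deg g}$,
and attach $\Gamma\times_{\Gamma'}Z=\coprod_{i=0}^5\phi^iZ$ equivariantly along the six new circles.
This gives a surface $W$ with an action of $\Gamma$.
Extend $r$ to a diffeomorphism of $W$ of order 6,
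by letting it agree with $\phi$ on $\phi^iZ$ for $0\leq i<5$.
Then $g=r^{\deg g}$ near $\partial W$, for all $g\in\Gamma$,
and $\phi$ is isotopic rel $\partial W$ to $r$ followed by $\psi$ on the copy $Z$.

We again write $\mu\in H^1(W;\Z)$ for the $r$-invariant extension of $\mu$.
It is fixed by $\psi$, and hence by $\phi$.
Every element of $\Gamma$ has the form $g\phi^i$ with $g\in\Gamma'$,
and so restriction to $Z$ shows that
\begin{equation}
\label{generic}
(\phi^{6j}-1)^ng\mu\neq0\quad\text{in }H^1(W;\Z),\quad
\text{for all }g\in\Gamma\setminus\langle\phi\rangle,\ j\neq0\text{ and }n\geq0.
\end{equation}

\section{Groups acting on trees}
\label{trees}

Let $G$ act without inversions on a tree in which every vertex has valence at least 2.
Suppose that for each vertex $v$ we have a surface group $\Pi_v<G$,
with $g\Pi_vg^{-1}=\Pi_{gv}$ for all $g\in G$.
Suppose also that if $e$ is an edge at $v$ then $\Pi_v<G_e$ and $G_e/\Pi_v\cong\Z$.
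If $v'$ is the other vertex of $e$, let
\[
\eta_{v,e}:\Pi_v\to G_e/\Pi_{v'}\cong\Z
\]
be the natural homomorphism.
It is defined up to sign, its kernel is $\Pi_v\cap\Pi_{v'}$,
and as an element of $H^1(\Pi_v;\Z)$ it is fixed by $G_e$.
We consider the following condition.

$(*)$ {\it If $e$ and $f$ are distinct edges at $v$ then $(g-1)^n\eta_{v,f}\neq0$,
for all $g\in G_e\setminus\Pi_v$ and $n\geq0$.}

\begin{lemma}
\label{path}
Assume $(*)$, and let $v_0,\dots,v_{n+1}$ be a geodesic path.
Then $\Pi_{v_0}\cap\dots\cap\Pi_{v_n}$ is not contained in $\Pi_{v_{n+1}}$.
\end{lemma}

\begin{proof}
Let $f$ be the last edge of the path, and let $\eta=\eta_{v_n,f}$.
If $n=0$ the assertion is that $\eta\neq0$, which is part of $(*)$.
If $n>0$ then by induction there is a $g\in\Pi_{v_0}\cap\dots\cap\Pi_{v_{n-1}}$
which is not in $\Pi_{v_n}$.
It fixes $v_0,\dots,v_n$, and so normalizes each of the groups
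$E_j=\Pi_{v_j}\cap\dots\cap\Pi_{v_n}$.
If $1\leq j\leq n$ then $E_j$ normalizes $\Pi_{v_{j-1}}$, which contains $g$,
and so $[g,E_j]\leq E_{j-1}$.
Therefore $(g-1)^nH_1(\Pi_{v_n};\Z)$ lies in the image of $E_0$.
If $\eta$ vanished on $E_0$ we would have $(g^{-1}-1)^n\eta=0$, contrary to $(*)$.
\end{proof}

\begin{proposition}
\label{meets}
Assume $(*)$, and let $N$ be a non-trivial normal subgroup of $G$.
Then $N\cap\Pi_v\neq1$ for every vertex $v$.
\end{proposition}

\begin{proof}
If $1\neq w\in N\cap\Pi_v$ and $z\in\Pi_v$ does not commute with $w$,
then $1\neq[w,z]\in N\cap\Pi_{v'}$ for every neighbour $v'$ of $v$.
So if the proposition fails then $N\cap\Pi_v=1$ for all $v$.
Assume this, and let $g\in N$.

Suppose that $g$ fixes no vertex, and let $v$ be a vertex on its axis.
Let $D$ be the intersection of the groups $\Pi_u$, for $u$ in the segment $[g^{-1}v,v]$.
If $z\in D$ then $gzg^{-1}z^{-1}\in N\cap\Pi_v=1$.
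Hence $D=gDg^{-1}$ lies in $\Pi_u$ for all $u\in[v,gv]$ as well.
This contradicts Lemma \ref{path}.

Thus $g$ fixes a vertex $v$, and it centralizes $\Pi_v$.
If $e$ is an edge at $v$ then $\eta_{v,ge}=\pm\eta_{v,e}$ is fixed by $G_e$,
and so $ge=e$, by $(*)$.
Now $g\in G_e$ acts trivially on $H^1(\Pi_v;\Z)$, and so $g\in\Pi_v$, by $(*)$ again.
Therefore $g=1$, and $N$ is trivial, a contradiction.
\end{proof}

\section{Normal subgroups and cyclic covers}
\label{covers}

If $u$ is a non-separating curve in a surface $X$,
let $X_u$ be the 6-fold cyclic cover defined by intersection number with $u$.
We call such covers {\it admissible}.
Every epimorphism $H_1(X^+;\Z)\to\Z/6\Z$ defines an admissible cover,
since it lifts to a primitive integral class.
If $u$ and $v$ meet once, let $X_{uv}$ be the fibre product of $X_u$ and $X_v$.
The preimage $v'$ of $v$ in $X_u$ is then a single non-separating curve,
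and $X_{uv}=(X_u)_{v'}$ is an admissible cover of $X_u$.

Throughout this section $F$ is a surface of genus $\geq2$.
Let $R$ be a normal subgroup of $\pi_1F$.
A loop in a finite cover $X$ of $F$ is {\it null} if its image in $F$ represents an element of $R$.
A diffeomorphism of $X$ is {\it good} if it maps the set of null loops onto itself.
The good diffeomorphisms form a group which is closed under isotopy,
and their lifts to further covers are good.
We say that $X$ is {\it full} if every element of $\Mod(X)$ is good.

\begin{lemma}
\label{full}
Let $X$ be a finite cover of $F$, and let $u$ and $v$ be curves in $X$ which meet once.
If $X_u$ and $X_v$ are full then so is $X_{uv}$.
\end{lemma}

\begin{proof}
If a curve $c$ in $X_u$ or in $X_v$ has connected preimage $\tilde{c}$ in $X_{uv}$,
then $T_{\tilde{c}}$ is a lift of $T_c^6$, and so is good.
This applies to a lift of $u$ to $X_u$.
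Let $\tilde{u}$ be its preimage.

Let $K$ be $X_u$ cut along $v'$.
Then $X_{uv}$ is a cycle of six copies $K_1,\dots,K_6$ of $K$,
and $\tilde{u}$ meets each of the six lifts of $v'$ once.
Every element of $\Mod(K)$ gives a good diffeomorphism of $X_{uv}$
which acts in the same way on all the $K_i$.

Since $X\setminus(u\cup v)$ has positive genus,
there is a curve $c\subset X\setminus v$ which meets $u$ once,
and which also meets some curve $d\subset X\setminus(u\cup v)$ once.
The preimage of $c$ in $X_u$ is a single curve in $K$.
It does not separate $K$, since it meets a lift of $d$ once.
Its copy $c_i\subset K_i$ is the whole preimage of one of the six lifts of $c$ to $X_v$,
and so $T_{c_i}$ is good.
On conjugating by the elements of $\Mod(K)$,
we see that the twists about all non-separating curves of $K_i$ are good.
These generate $\Mod(K_i)$, and the result follows from Lemma \ref{cycle}.
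\end{proof}

Now fix curves $u$ and $v$ in $F$ which meet once.
Let $Y\subset F_u$ be a subsurface which has non-empty geodesic boundary
for some hyperbolic metric on $F_u^+$.

\begin{lemma}
\label{collapse}
If $F_u$ and $F_v$ are full and some essential loop in $Y$ is null, then $R=\pi_1F$.
\end{lemma}

\begin{proof}
If $X$ and one of its admissible covers are full then all its admissible covers are full,
since $\Mod(X)$ is transitive on non-separating curves.
By Lemma \ref{full} this applies to $X=F_u$.
Moreover, if all admissible covers of a surface $X$ are full,
then Lemma \ref{full} shows that each of them has a full admissible cover in turn.
By induction, every iterated admissible cover of $F_u$ is full.

The group $\pi_1Y$ is free and non-abelian,
so it contains a non-trivial commutator $w$ which is null.
This is not a proper power, so its closed geodesic, which lies in $Y$, is primitive.
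Thus $\langle w\rangle$ is the centralizer of $w$ in the surface group $H=\pi_1F_u^+$.
The self-intersections of the geodesic correspond to finitely many double cosets
$\langle w\rangle h_j\langle w\rangle$, with $h_j\notin\langle w\rangle$.
If a subgroup of $H$ contains $w$ but none of the $h_j$,
then the corresponding lift of the geodesic is simple.

Choose a homomorphism $q$ from $H$ to a finite 2-group such that $q([w,h_j])\neq1$ for all $j$.
Let $H_i$ be a subgroup of finite index which contains $w$, starting with $H_0=H$.
If $q(H_i)\neq\langle q(w)\rangle$
then there is an epimorphism $H_i\to\Z/2\Z$ which factors through $q$ and kills $w$.
There is also an epimorphism $H_i\to\Z/3\Z$ which kills $w$.
The intersection $H_{i+1}$ of their kernels defines an admissible cover,
and $q(H_{i+1})$ is smaller than $q(H_i)$.
After finitely many steps $q(H_i)=\langle q(w)\rangle$, and then $H_i$ contains no $h_j$.

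We thus obtain an iterated admissible cover $X$ of $F_u$
containing a null curve which is essential in $X^+$.
If this curve separates, we pass to the admissible cover given by a homomorphism
to $\Z/6\Z$ which is onto on each side, where its lifts do not separate.
So we may assume that it is non-separating.
Since $X$ is full, all non-separating curves in $X$ are null,
and hence all loops in $X$ are null.

Whenever all loops in an admissible cover $X'_c$ of a full surface $X'$ are null,
the non-separating curve $c$ is null, and so all loops in $X'$ are null.
On descending the tower we find that $\pi_1F_u\leq R$.
The same remark, applied to $F_{uv}\to F_v$, gives $\pi_1F_v\leq R$.
These two subgroups generate $\pi_1F$.
\end{proof}

Let $x,y:\pi_1F\to\Z$ be the intersection numbers with $u$ and $v$.
Let $E=\pi_1F\times\Z$, with second coordinate $t$,
and put $P=\ker(6t+x)$ and $P'=\ker(6t+y)$.
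Projection to $\pi_1F$ identifies $P$ with $\pi_1F_u$ and $P'$ with $\pi_1F_v$.

\begin{proposition}
\label{product}
Let $N$ be a normal subgroup of $E$ such that $N\cap P$ is invariant under $\Mod(F_u)$
and $N\cap P'$ is invariant under $\Mod(F_v)$.
If $N$ meets the subgroup $\pi_1Y$ of $P$ non-trivially then $P\leq N$.
\end{proposition}

\begin{proof}
We use bars for images in $E/N$.
The preimage of $HP(\overline{E})$ in $E$ contains the central factor $\Z$,
and so it has the form $R\times\Z$, with $R$ normal in $\pi_1F$.
Since $HP(\overline{P})=\overline{P}\cap HP(\overline{E})$,
the subgroup $R\cap\pi_1F_u$ corresponds to the preimage of $HP(\overline{P})$ in $P$.
It is therefore invariant under every automorphism of $P$ which preserves $N\cap P$.
So $F_u$ is full with respect to $R$, and likewise $F_v$ is full.
By Lemma \ref{collapse}, $R=\pi_1F$.
Thus the finitely generated group $\overline{E}$ is nilpotent.

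Suppose that $\overline{P}\neq1$.
Then for some prime $p$ the kernel $L$ of $H_1(F_u;\F_p)\to H_1(\overline{P};\F_p)$
is a proper subspace, and it is invariant under $\Mod(F_u)$.
Let $\rho$ generate the deck group of $F_u\to F$.
Its action on homology is induced by conjugation in $E$,
and so $L$ contains the image of $(\rho-1)^n$, for some $n$.
As 6 is not a power of $p$, the element $(\rho-1)^n$ of $\F_p[\Z/6\Z]$ is not zero.
Take two curves in $F\setminus u$ which meet once,
and let $c$ and $d$ be lifts to $F_u$ which meet.
Then $z=(\rho-1)^n[c]\in L$ has non-zero intersection number with $d'=\rho^id$, for some $i$.
Hence $L$ contains $T_{d'}z-z$, which is a non-zero multiple of $[d']$.
So $L$ contains the classes of all non-separating curves.
These span $H_1(F_u;\F_p)$, which is a contradiction.
\end{proof}

The last paragraph is a variant of the argument for \cite[Theorem C]{HK},
where a torus fibre dies in the pro-$p$ completion unless the monodromy is unipotent mod $p$.

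\section{Construction of the manifolds}
\label{construction}

{\bf The fibre.}
Let $B$ be the surface with one boundary component obtained by attaching
a twice-holed torus to $W$.
We call this twice-holed torus the {\it spare handle} of $B$.
Give $\R^2/\Z^2$ the coordinates $x$ (horizontal) and $y$ (vertical).
Delete a disc from each of the annuli $0<y<\frac12$ and $\frac12<y<1$,
and replace these discs by copies $B_0\supset W_0$ and $B_1\supset W_1$ of $B\supset W$, respectively.
Let $\Theta$ be the resulting closed surface.
The horizontal circles $y=0$ and $y=\frac12$ cut it into
$\Theta_0\supset B_0$ and $\Theta_1\supset B_1$.

We regard $x$ and $y$ as classes in $H^1(\Theta;\Z)$ which vanish on $B_0\cup B_1$,
and we represent $x$ by a smooth map $x:\Theta\to\R/\Z$ which is zero near $B_0\cup B_1$.
We extend $\mu\in H^1(W_1;\Z)$ by zero to $\Theta$.
It is represented by a map $\mu:\Theta\to\R/\Z$ which is zero
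outside thin annuli around the six copies of $q_1$ in $W_1$.
These annuli miss the copies of $Z'$.
Let
\[
\Sigma=\{(p,t)\in\Theta\times\R/\Z\mid6t+x(p)=0\},\qquad\rho(p,t)=(p,t+\tfrac16).
\]
This is a 6-fold cyclic cover of $\Theta$, with deck group $\langle\rho\rangle$.
It is a torus with 12 holes, each filled by a copy of $B$.
A {\it half} of $\Sigma$ is a subsurface which contains exactly six of these copies of $B$,
and is bounded by two disjoint non-separating curves of the holed torus.
The preimage $Y_0$ of $\Theta_0$ is a half.

Identify the preimage of $W_j$ with $W\times\Omega_j$, where $\Omega_j$ is a copy of $\Z/6\Z$,
by letting $(w,i)$ correspond to $(r^{-i}w,i/6)$.
Then $\rho(w,i)=(rw,i+1)$.
From now on $I$ denotes one of the two sets $\{1\}$ and $\{0,1\}$,
which we abbreviate to $1$ and $01$ in subscripts.
Let $\Omega_I=\coprod_{j\in I}\Omega_j$,
and let $S_I$ be the complement in $\Sigma$ of the interior of $W\times\Omega_I$.

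Let $\mathcal{D}_I$ be the group of diffeomorphisms $f$ of $\Sigma$ which act on
(a collared neighbourhood of) $W\times\Omega_I$ as $r^i\times s$,
for some $i\in\Z/6\Z$ and some permutation $s$.
We write $\deg f=i$.
Thus $\deg\rho=1$, and there is an exact sequence
\[
1\to\Mod(S_I)\to\pi_0\mathcal{D}_I\to\Z/6\Z\times\mathrm{Sym}(\Omega_I)\to1.
\]
If $g\in\Gamma$ and $\deg g=\deg f$,
let $g\star_If$ be the diffeomorphism which is $f$ on $S_I$ and $g\times s$ on $W\times\Omega_I$.
The map $(g,f)\mapsto g\star_If$ is a homomorphism on the group of all such pairs.

\begin{lemma}
\label{closure}
The normal closure $\mathcal{N}_I$ of $\rho$ in $\pi_0\mathcal{D}_I$
contains $\Mod(S_I)$, and is finitely generated.
Any half of $\Sigma$ is carried to any other by an element of $\mathcal{N}_{01}$.
\end{lemma}

\begin{proof}
Let $c$ and $d$ be curves in a spare handle which meet once.
Modulo $\mathcal{N}_I$ the twist $T_c$ is equal to $T_{\rho c}$, and so commutes with $T_d$.
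By the braid relation, $T_c$ and $T_d$ then have the same image.
All pairs of curves in $S_I$ which meet once are equivalent under $\Mod(S_I)$.
So the image of $\Mod(S_I)$ is cyclic, by Theorem \ref{mcg}(a),
and hence trivial, by Theorem \ref{mcg}(b).
(This is a standard argument; compare \cite{LM}.)
Thus $\Mod(S_I)$ is a subgroup of finite index in $\mathcal{N}_I$,
which is therefore finitely generated.

The image of $\mathcal{N}_I$ in $\Z/6\Z\times\mathrm{Sym}(\Omega_I)$ is normal and not central,
and so it contains the alternating group.
By the classification of surfaces,
any two halves are related by an element of $\mathcal{D}_{01}$ of degree 0.
We can make its permutation even by interchanging two copies of $W$ within one half.
\end{proof}

{\bf The boundary components.}
Let $\psi_I:\Theta\to\Theta$ be $\psi$ on each copy of $Z$ in $\bigcup_{j\in I}W_j$,
and the identity elsewhere.
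Let $C_{I,m}$ be the mapping torus of $\psi_I^m$, with circle coordinate $t\in\R/\Z$.
Away from the copies of $Z'$ in $\bigcup_{j\in I}W_j$ it is a product with $S^1$.
The map
\[
\xi=6t+x:C_{I,m}\to\R/\Z
\]
is a fibration, and we identify its fibre $\xi^{-1}(0)$ with $\Sigma$.

\begin{lemma}
\label{boundary}
If $m\equiv1$ mod $6$ then the monodromy of $\xi$ is isotopic to a conjugate of
$\phi^m\star_I\rho$ by a product of powers of $\psi$ on the copies of $Z$ in $W\times\Omega_I$.
\end{lemma}

\begin{proof}
The monodromy is given by flowing for time $\frac16$ in the $t$-direction.
Up to isotopy, both it and $\phi^m\star_I\rho$ are composites of $\rho$
with powers of $\psi$ on these copies of $Z$.
In both cases the exponents add up to $m$ along each $\rho$-orbit of copies.
Any two such maps are conjugate in the manner stated.
\end{proof}

We use this to identify the mapping torus of $\phi^m\star_I\rho$ with $C_{I,m}$.
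The conjugating map is the identity on $S_I$,
and preserves $Y_0$ and the class $\mu$ on each copy of $W$.

We shall glue by two diffeomorphisms of $C_{I,m}$.
Let $\delta\subset\Theta_1$ be a curve which is Poincar\'e dual to $y+\mu$
and misses the copies of $Z'$.
(It is a band sum of a horizontal circle with six copies of $q_1$.)
Let $h$ be a diffeomorphism of $\Theta$ which is the identity on $B_0\cup B_1$
and which exchanges the two directions of the torus, with $h^*x=y$ and $h^*y=-x$.
Put
\[
\tau(p,t)=(T_\delta(p),t)\qquad\text{and}\qquad\sigma(p,t)=(h(p),t+\mu(p)).
\]
Both maps are supported where $C_{I,m}$ is a product.
For $\epsilon=\pm1$ we have, in cohomology,
\begin{equation}
\label{classes}
(\tau^\epsilon)^*\xi-\xi=\pm(y+\mu)\qquad\text{and}\qquad
(\sigma^\epsilon)^*\xi-\xi=\epsilon(y+6\mu)-x.
\end{equation}

{\bf The pieces.}
Let $L_I$ be the bundle in which $\Gamma$ acts on $\Sigma$ by $g\mapsto g\star_I\rho^{\deg g}$.
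Non-trivial elements of finite order have non-zero degree,
so they have no fixed points in $S_I$ and preserve no component of $W\times\Omega_I$.
Thus $L_I$ is a manifold, and $\partial L_I=C_{I,1}$.

We next define a bundle $V_I$.
If $I=\{0,1\}$ let $f_1=\rho$.
If $I=\{1\}$ let $f_1$ agree with $\phi\star_{01}\rho$ on $W\times\Omega_0$ and with $\rho$ elsewhere.
In either case $f_1\in\mathcal{D}_I$ has degree 1, its class is in $\mathcal{N}_I$, and
\[
\phi\star_If_1=\phi\star_{01}\rho.
\]
Since $\rho$ has finite order, every element of $\mathcal{N}_I$ is a product of conjugates of $\rho$.
So we may choose conjugates $f_i=e_i\rho e_i^{-1}$ in $\mathcal{D}_I$, for $2\leq i\leq k$,
whose classes generate $\mathcal{N}_I$,
and such that $f_0=(f_1\cdots f_k)^{-1}$ has the same class in $\pi_0\mathcal{D}_I$ as $\rho$.
We may take $k$ as large as we like.
Comparing degrees gives $k\equiv5$, and so $m_0=5k-6\equiv1$ mod 6.
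Let $V_I$ be the bundle in which $\Delta_k$ acts by $g_i\mapsto g_i\star_If_i$.

Let $e_1=1$ and $e_0=\rho^{\deg d_0}$.
For $i\geq2$ we multiply $e_i$ on the right by a power of $\rho$, so that $\deg e_i=\deg d_i$.
Conjugation by $d_i\star_Ie_i$, followed by Lemma \ref{boundary},
identifies the boundary components as
\[
\partial_0V_I=C_{I,m_0},\qquad\partial_1V_I=C_{01,1},\qquad
\partial_iV_I=C_{I,1}\quad(2\leq i\leq k).
\]
In each case the fibre of the bundle is the fibre of $\xi$.
The identifications of the fibre with $\Sigma$ at $\partial_0$ and at $\partial_1$
differ by a map which preserves $S_I$, $Y_0$ and the set of halves.
With either identification, Lemma \ref{closure} gives the following.

(M1) {\it Every element of $\Mod(S_I)$ is represented by the restriction to $S_I$
of a monodromy map of $V_I$.}

(M2) {\it Any half is carried to any other, up to isotopy, by a monodromy map of $V_{01}$.}

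{\bf The manifold.}
Take two copies $U,U'$ of $V_{01}$ and two copies $V,V'$ of $V_1$.
Glue $\partial_0U$ to $\partial_0U'$ by $\sigma$,
glue $\partial_0V$ to $\partial_0V'$ by $\sigma$,
and glue $\partial_1U$ to $\partial_1V$ by $\tau$:
\[
U'\ \overset{\sigma}{\longleftarrow}\ U\ \overset{\tau}{\longrightarrow}\ V\
\overset{\sigma}{\longrightarrow}\ V'.
\]
Each remaining boundary component is $C_{I,1}$ for some $I$,
and we attach a copy of $L_I$ to it by $\tau$.
Let $M$ be the resulting closed smooth 4-manifold, and let $G=\pi_1M$.

The pieces are aspherical, and are glued along aspherical $\pi_1$-injective boundary components,
in the pattern of a tree.
Hence $M$ is aspherical and orientable.
The group $G$ acts on the Bass-Serre tree of this decomposition as in Section \ref{trees},
with the fibre subgroups as the groups $\Pi_v$.

\begin{lemma}
\label{eta}
The action of $G$ satisfies $(*)$.
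Moreover, for every edge $e$ at a vertex $v$,
some element of $\ker\eta_{v,e}$ is conjugate in $G_v$ to an element
on which $\eta_{v,e}$ has value $\pm1$.
\end{lemma}

\begin{proof}
In the coordinates given by the boundary component corresponding to $e$,
the class $\eta_{v,e}$ is the restriction to $\Sigma$ of one of the classes in (\ref{classes}).
So its restriction to each copy $W\times\{\omega\}$ is a multiple of $\mu$.
For $\omega\in\Omega_1$ this multiple is $\pm\mu$ if we glued by $\tau$,
and $\pm6\mu$ if we glued by $\sigma$.

Suppose that $v$ corresponds to a piece $L_I$ or $V_I$.
The edges at $v$ correspond to the boundary lines of $\widetilde{O}$,
and so to the cosets in $\Gamma/\langle\phi\rangle$.
Let $e$ and $f$ correspond to distinct cosets $d\langle\phi\rangle$ and $d'\langle\phi\rangle$.
In the original coordinates on the fibre,
the restriction of $\eta_{v,f}$ to some component of $W\times\Omega_I$
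is a non-zero multiple of $d'\mu$.
If $g\in G_e\setminus\Pi_v$ then some positive power $g^l$ acts on each of these components
as $d\phi^{6j}d^{-1}$, with $j\neq0$.
If $(g-1)^n$ annihilated $\eta_{v,f}$ then so would $(g^l-1)^n$,
and then $(\phi^{6j}-1)^nd^{-1}d'\mu=0$.
This contradicts (\ref{generic}), and so $(*)$ holds.

If the piece is $V_I$, then $\eta_{v,e}$ is 0 on a non-separating curve in a spare handle,
and $\pm1$ on a vertical circle.
These are both non-separating curves in $S_I$, and so the second assertion follows from (M1).
If the piece is $L_I$ then we glued by $\tau$.
On a copy of $W$ in $W\times\Omega_1$ the class $\eta_{v,e}$ is then $\pm\mu$,
so it is 0 on $p_2$ and $\pm1$ on $p_1$.
The monodromy of $a$ carries $p_1$ to $p_2$.
\end{proof}

\section{Simplicity and Theorem A}
\label{simple}

Let $N$ be a non-trivial normal subgroup of $G$.
The set of loops in a fibre which represent elements of $N$
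is invariant under the monodromy of the corresponding piece.
By Proposition \ref{meets} and Lemma \ref{eta}, it contains essential loops.

\begin{lemma}
\label{half}
Some essential loop in the half $Y_0$ of the fibre of $U$ represents an element of $N$.
\end{lemma}

\begin{proof}
Let $C=\partial_0U$, and let $\Pi$ and $\Pi'$ be the fibre subgroups of $U$ and $U'$ in $\pi_1C$.
Let $\nu$ be the least geometric intersection number
of a non-trivial element of $N\cap\Pi$ with the boundary of a half of the fibre of $U$.
By (M2) this minimum is the same for every half.
Define $\nu'$ in the same way, using $U'$.

Consider the action of $\pi_1C$ on the tree dual to the two tori $\partial\Theta_0\times S^1$.
These tori are invariant under the flow in the $t$-direction, which is transverse to both fibrations.
So for each of $\Pi$ and $\Pi'$ this is the tree dual to the curves
in which the tori meet the fibre,
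and translation length is intersection number with these curves.
For $\Pi$ the curves are the two components of $\partial Y_0$.
For $\Pi'$ they form the preimage in $\Sigma$ of $h(\partial\Theta_0)$.
The class $x$ vanishes on $h(\Theta_0)$ and on $h(\Theta_1)$.
Hence this preimage has 12 components,
which cut $\Sigma$ into a cycle of 12 pieces, each containing one copy of $B$.
They fall into six opposite pairs, and each such pair bounds a half.

Choose $w\neq1$ in $N\cap\Pi$ with translation length $\nu$,
and a vertex $o$ of the tree with $d(o,wo)=\nu$.
The stabilizer of $o$ in $\Pi$ is non-abelian,
and so it contains an element $z$ which does not commute with $w$.
Since $\pi_1C/\Pi'$ is abelian, $w'=wzw^{-1}z^{-1}$ is a non-trivial element of $N\cap\Pi'$.
Moreover,
\[
d(o,w'o)\leq d(o,wo)+d(o,zw^{-1}o)=2\nu.
\]
So $w'$ has intersection number at most $2\nu/6$ with one of the six opposite pairs.
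Thus $\nu'\leq\nu/3$.
The same argument, with $h^{-1}$ in place of $h$, gives $\nu\leq\nu'/3$.
Therefore $\nu=0$.
So some essential loop in $Y_0$ or in the complementary half represents an element of $N$,
and by (M2) we may take it to be in $Y_0$.
\end{proof}

\begin{lemma}
\label{fibre}
The fibre subgroup of $U$ is contained in $N$.
\end{lemma}

\begin{proof}
Since $\delta\subset\Theta_1$, the map $\tau$ is the identity over $\Theta_0$.
Hence the fibres of $U$ and $V$ in $\partial_1U=\partial_1V$ have the half $Y_0$ in common.
So the conclusion of Lemma \ref{half} also holds for $V$.

Let $F$ be the complement in $\Theta$ of the interior of $W_1$.
Then $\partial_0V$ contains $F\times S^1$ as a $\pi_1$-injective submanifold,
on which $\sigma$ is $h\times\mathrm{id}$.
The classes $x$ and $y$ are dual to two curves $u$ and $v$ in $F$ which meet once.
In the notation of Proposition \ref{product}, $E=\pi_1(F\times S^1)$,
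while $F_u$ and $F_v$ are the subsurfaces $S_1$ of the fibres of $V$ and $V'$,
with fundamental groups $P$ and $P'$.
By (M1), the subgroups $N\cap P$ and $N\cap P'$ are invariant under the two mapping class groups.
The half $Y_0$ lies in $F_u$, and both it and its complement in $F_u^+$ have positive genus.
So it has geodesic boundary for some hyperbolic metric on $F_u^+$.
Proposition \ref{product}, applied to $N\cap E$, now shows that $P\leq N$.

In particular, $\pi_1Y_0\leq N$.
Returning to $U$ and using (M2),
we see that $N$ contains the fundamental group of every half of the fibre of $U$.
Each copy of $B$ lies in some half, as do a horizontal and a vertical circle of the holed torus.
Hence these subgroups normally generate $\pi_1\Sigma$.
\end{proof}

\begin{theorem}
\label{main}
The group $G=\pi_1M$ is simple.
\end{theorem}

\begin{proof}
By Lemma \ref{fibre}, $N$ contains one of the groups $\Pi_v$.
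Let $e$ be an edge joining $v$ to $v'$.
Then $N$ contains $\ker\eta_{v',e}=\Pi_v\cap\Pi_{v'}$.
By Lemma \ref{eta} it also contains an element of $\Pi_{v'}$
on which $\eta_{v',e}$ is $\pm1$, and so $\Pi_{v'}\leq N$.
Moreover $\eta_{v',e}$ is onto, and so $G_e=\Pi_v\Pi_{v'}\leq N$.
By induction, $N$ contains all the edge groups.

The groups $\Gamma$ and $\Delta_k$ are normally generated by their boundary elements,
so $N$ contains all the vertex groups.
These generate $G$, since the pieces are glued in the pattern of a tree.
Thus $N=G$.
\end{proof}

The boundary components have Euler characteristic 0,
so $\chi(M)$ is the sum of the Euler characteristics of the pieces.
These are $\chi(L_I)=|\chi(\Sigma)|/6$ and $\chi(V_I)=(k-1)|\chi(\Sigma)|$.
Since $k$ may be arbitrarily large, so may $\chi(G)=\chi(M)$.
This completes the proof of Theorem A.

\section{Higher dimensions}
\label{higher}

We follow the last step of the proof of \cite[Theorem 8.1]{HK},
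with a torus in place of the circle.

\begin{proof}[Proof of Theorem B]
Let $M$ and $G$ be as above.
Since $G$ is perfect, $H_2(M;\Z)$ is free abelian of rank $\chi(M)-2$,
and we may assume that this rank is at least $n-4$.
Choose an epimorphism $H_2(M;\Z)\to\Z^{n-4}$,
and let $X$ be the principal $T^{n-4}$-bundle over $M$ with the corresponding Euler class.
Then $X$ is a closed orientable aspherical $n$-manifold,
and $\pi=\pi_1X$ is a central extension of $G$ by $A=\Z^{n-4}$.
The exact sequence
\[
H_2(G;\Z)\to A\to H_1(\pi;\Z)\to H_1(G;\Z)=0
\]
shows that $\pi$ is perfect.
If a normal subgroup $N$ of $\pi$ is not contained in $A$ then $NA=\pi$, by Theorem \ref{main}.
So $\pi/N$ is abelian, and hence trivial.

Thus every non-trivial quotient of $\pi$ maps onto the infinite group $G$,
and so $\pi$ has no non-trivial finite quotient.
Finitely generated linear groups are residually finite, by Mal'cev's theorem,
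and so the finite dimensional representations of $\pi$ are trivial.
\end{proof}

For $n\geq5$ these groups have non-trivial centre,
and we do not know whether there is a simple $PD_n$-group.
Our argument depends on the fibre being a surface.
A simple $PD_3$-group, if there is one, cannot be the fundamental group of a 3-manifold.

\end{document}
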